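\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\Rr}{\mathrm{Re}\,}
\newcommand{\Ii}{\mathrm{Im}\,}
\newcommand{\ii}{\mathbf i}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}

\begin{document}
\title{\bf Asymptotics of Turaev--Viro invariants of $3$-manifolds with totally geodesic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the volume conjecture of Chen and Yang for every compact orientable hyperbolic $3$-manifold with nonempty totally geodesic boundary. The proof pairs the quantum $6j$-symbols of level $r$ with the $b$-$6j$ symbols in two ways. The pairing at $b^2=\frac2r$ gives the lower bound after links are inserted. The pairing at $b^2=\frac{r+2}r$ gives a recurrence in the level, which together with a sharp upper bound allows us to remove the links.
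\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{CY}, Chen and Yang conjectured that the Turaev--Viro invariants of a hyperbolic $3$-manifold at the root of unity $e^{2\pi\ii/r}$ grow exponentially, at a rate given by the volume. Their conjecture is a counterpart of Kashaev's \cite{Ka}. It has been verified for particular families, such as the complements of the figure-eight knot \cite{DKY} and of the fundamental shadow links \cite{BDKY}, and certain Dehn fillings of these \cite{Oh,Sh,MWYY}. General upper bounds that are linear in the volume, but not sharp, were obtained in \cite{DK,BDKY}. For manifolds with totally geodesic boundary, Yang \cite{Ya} proved a relative version at small cone angles, and Meng, Wu and Yang \cite{MWY} recently proved the conjecture for those that have an ideal triangulation with a single edge. In the opposite direction, Liu, Ming, Sun, Wu and Yang \cite{LMSWY} used $b$-$6j$ symbols to construct invariants that decay at the rate of the volume.

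In this paper, we prove the conjecture for all compact orientable manifolds with totally geodesic boundary.

\subsection{Turaev--Viro invariants and volume}

Throughout, $r$ is odd, $A=e^{\pi\ii/r}$ and $\zeta=A^2$. We write $\mathrm{TV}_r(M)$ for the Turaev--Viro invariant of \cite{CY} at $\zeta$. Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a compact orientable hyperbolic $3$-manifold with nonempty totally geodesic boundary. Then
$$\lim_{r\to\infty}\frac{2\pi}{r}\log|\mathrm{TV}_r(M)|=\Vol(M).$$
\end{theorem}

For a closed oriented manifold $N$, let $Z_r$ be the $SO(3)$ invariant of \cite{BHMV}, regarded as a linear function on the Kauffman bracket skein module of $N$. Its value on the empty link is $Z_r(N)$. By \cite[Theorem 1.2]{Ya}, $|\mathrm{TV}_r(M)|$ and $|Z_r(DM)|$ differ by a factor $r^{O(1)}$. The double $DM$ is a closed hyperbolic manifold with $b_1>0$ and volume $2\Vol(M)$.

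\subsection{Inserted links}

Let $N$ be closed and hyperbolic with $b_1(N)>0$, and put $v=\Vol(N)/4\pi$. Fix a Heegaard surface $\Sigma$ and finitely many simple closed curves on it. A \emph{word} $w$ is a product of $|w|$ of these curves, stacked in $\Sigma\times I$. It is \emph{even} if it is zero in $H_1(N;\Z/2)$. Theorem \ref{main} follows from three estimates.

\begin{proposition}\label{upper}
There is $C$ such that $|Z_r(w)|\le C^{|w|}e^{vr+o(r)}$, uniformly for $|w|\le r/10$.
\end{proposition}

\begin{proposition}\label{lower}
Let $N=DM$. There are disjoint framed knots in $N$ with the following property. For all $\rho,\delta>0$ and all large $r$, there is a combination $\sum c_ww$ of even monomials in these knots such that
$$\sum c_wZ_r(w)=1\qquad\text{and}\qquad\sum|c_w|\rho^{|w|}\le e^{-(v-\delta)r}.$$
The knots are the curves $\lambda_e,\gamma_B$ of Subsection \ref{blocks}, and each $\gamma_B$ occurs at most once in a monomial.
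\end{proposition}

\begin{theorem}\label{remove}
There are $\rho,\epsilon,c>0$ such that for all large $r$ and all even words with $|w|\le\epsilon r$,
$$|Z_r(w)|\le\rho^{|w|}\big(|Z_r(N)|+e^{(v-c)r}\big).$$
\end{theorem}

\begin{remark}
We do not treat cusped manifolds, or closed manifolds other than doubles. For closed $N$ with $b_1(N)>0$, only the analogue of Proposition \ref{lower} is missing.
\end{remark}

Several of the ideas we use have earlier sources. The relation between two levels through a state integral is a form of the quantum modularity of Zagier and Garoufalidis \cite{Za,GZ}, and of the evaluation at rational $b^2$ in \cite{GK}. Section \ref{secL} is modeled on the twisted period relations of \cite{ChM}. The towers in Section \ref{secU} follow Howie \cite{Ho} and Agol \cite{Ag}. The comparison with the figure-eight knot complement adapts arguments of Bowen \cite{Bo} and L\"oh--Pagliantini \cite{LP}, and the use of characteristic polynomials in skein algebras follows \cite{FKL}.

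\section{Quantum $6j$-symbols and $b$-$6j$ symbols}

Let $Q=b+b^{-1}$. The double sine function $S_b$ has its poles at $-kb-k'b^{-1}$, $k,k'\ge0$, and satisfies
$$S_b(z+b^{\pm1})=2\sin(\pi b^{\pm1}z)S_b(z),\qquad S_b(z)S_b(Q-z)=1,\qquad S_b(b)=b.$$
Put $\{x\}=2\sin\frac{2\pi x}r$ and $\{x\}!=b^{-1}S_b((x+1)b)$ with $b^2=2/r$. For integers $0\le x<r$ we have $\{x\}!=\{1\}\cdots\{x\}$, and $1/\{x\}!=0$ at negative integers.

\subsection{Blocks and state sums}\label{blocks}

A \emph{block} is the exterior of the tetrahedral graph in $S^3$. Its boundary consists of six annuli, the \emph{edges}, with cores $\lambda_1,\dots,\lambda_6$, and four pairs of pants, the \emph{faces} $(123),(156),(246),(345)$. It is the product of a four-holed sphere and an interval, with $\lambda_1$ on the top and $\lambda_4$ on the bottom. Let $\gamma$ be a curve in the four-holed sphere meeting each of these twice. By the presentation in \cite{BP}, the skein module of the block is free over the polynomials in $\lambda_1,\dots,\lambda_6$, with basis $1,\gamma$. At $A=1$ it is the coordinate ring of an irreducible double cover $\mathcal Y$ of $\C^6$.

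A \emph{presentation} of $N$ is obtained by gluing blocks $B$ along their faces $F$, and filling each resulting torus $e\in E$ along a slope that meets its curve $\lambda_e$ once. Recall that the skein module $\Sk_1(N)$ at $A=1$ is the coordinate ring of the $SL_2(\C)$ character scheme \cite{Ba,PS}. We use two presentations.
\begin{enumerate}[(P1)]
\item An ideal triangulation of $M$ gives a presentation of $DM$. The blocks are the doubled tetrahedra, and the $\lambda_e$ are the doubled edges.
\item Every $N$ has a presentation in which the $\lambda_e$ generate the algebra $\Sk_1(N)$. Indeed, take a link whose components generate it. Apply the construction of shadows in \cite{CT} to the dual link of an integral surgery on this link, and cap off the boundary of the shadow.
\end{enumerate}

We give an edge an even color $2j$, and write $n=2j+1$, $X=-\zeta^n$ and $\lambda=X+X^{-1}$. A coloring is \emph{admissible} if on each face the $j$'s satisfy the triangle inequalities and have sum at most $r-2$. Let $T_1,\dots,T_4$ be the sums of the $j$'s over the four faces of a block. Let $Q_1,Q_2,Q_3$ be their sums over $(1245),(1346),(2356)$, and let $Q_4=r-2$. Define
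$$s(j,k)=\prod_i\frac1{\{k-T_i\}!}\prod_l\frac1{\{Q_l-k\}!},\qquad f_0(j)=\sum_{k=T_4}^{Q_1}s(j,k).$$
This is the Racah sum. It makes sense for complex $j$ on each hyperplane $Q_1-T_4=\nu$ with $\nu\in\{0,\dots,r-1\}$. Let $f_1$ be the evaluation of the colored tetrahedral graph together with $\gamma$, in the same normalization. For a face $F=(abc)$ put
$$\delta_F=\{j_a+j_b-j_c\}!\,\{j_a-j_b+j_c\}!\,\{-j_a+j_b+j_c\}!\,\{r-2-j_a-j_b-j_c\}!.$$
The product $\delta$ of these over the faces of a block is $\prod_{i,l}\{Q_l-T_i\}!$.

An \emph{insertion} is a function $c$ of the $\lambda_e$ and $\gamma_B$ of degree at most one in each $\gamma_B$. We regard it as a row vector of functions of $\lambda$. The shadow formula \cite{Tu} reads
\begin{equation}\label{sum}
Z_r(c)=\kappa_r\sum_jc(\lambda)\,\mathbf F_r(j),\qquad
\mathbf F_r=\prod_e\{n_e\}u(j_e)^{g_e}\prod_F\delta_F\bigotimes_B\binom{f_0}{f_1}.
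\end{equation}
Here $\mathbf F_r=0$ at inadmissible colorings, $u(j)=(-1)^j\zeta^{j(j+1)}$, and the $g_e$ are integers, all zero in (P1). Also $|\kappa_r|=r^{O(1)}$ and $|\kappa_{r+2}/\kappa_r|\to1$. Since $|\lambda_e|\le2$ and $|\mathbf F_r|\le e^{Cr}$, the bound in Proposition \ref{upper} also holds for monomial insertions of degree greater than $r/10$.

\subsection{The difference system}

Write $j$ for $j_1$, and put
\begin{align*}
\mathsf A(j)&=\{j+j_2-j_3\}\{j-j_2+j_3\}\{j+j_5-j_6\}\{j-j_5+j_6\},\\
\mathsf C(j)&=\{j_2+j_3+1+j\}\{j_2+j_3+1-j\}\{j_5+j_6+1+j\}\{j_5+j_6+1-j\}.
\end{align*}
The curves $\lambda_4$ and $\gamma$ act on the four-holed sphere by the three-term operators of $q$-Racah type computed in \cite{MP}. Eliminating one term at a time gives
\begin{equation}\label{sys}
\begin{split}
f_1(j)+p(j)f_0(j)&=c\,\frac{\mathsf A(j+1)}{\{2j+2\}}f_0(j+1),\\
f_1(j)+p(-1-j)f_0(j)&=-c\,\frac{\mathsf C(j)}{\{2j\}}f_0(j-1).
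\end{split}
\end{equation}
Here $|c|=1$, and $\{2j+2\}p(j)$ is a Laurent polynomial in $X_1$ whose coefficients are polynomials in $\lambda_2,\dots,\lambda_6$. The same equations hold for every edge, with the curve $\gamma$ belonging to that edge. For edge $4$ this is the same curve. For the others it is a unit times $\gamma$ plus a polynomial in the $\lambda$'s, because it also gives a basis. We call these twelve equations the \emph{system}. By Zariski density, \eqref{sys} holds on the hyperplanes above.

The system expresses a shift of $(f_0,f_1)$ by an invertible \emph{transfer matrix}, rational in $X$. Its denominators are products of the \emph{wall factors} $1+\zeta^kX_aX_b^{\pm1}X_c^{\pm1}$, for faces $(abc)$, and $1-\zeta^kX_e^2$. Grade by the $\Z/2$-vector space generated by the edges modulo the faces, giving $X_e$ degree $e$ and $\gamma$ the sum of the edges $1$ and $4$. Then $\mathsf A$ and $\mathsf C$ have degree $0$, and $p$ has the degree of $\gamma$.

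The \emph{dual system} is obtained by exchanging $\mathsf A$ and $\mathsf C$. If $f$ solves the system, then $f(-1-j_1,\dots,-1-j_6)$ solves the dual system. So does $\delta f$, because $\delta(j+1)/\delta(j)=\mathsf A(j+1)/\mathsf C(j+1)$. For a solution $f$ and a dual solution $\phi$, the two lines of \eqref{sys} show that
$$\langle f,\phi\rangle=f_0\phi_1-f_1\phi_0$$
is invariant under all integer shifts of $j$.

\begin{lemma}\label{tel}
Write an equation of the system as a linear relation among shifts of $f_0$, and replace $f_0$ by $s(j,k)$. The result has the form $h(k+1)-h(k)$. Here $h$ is a Laurent polynomial in $Y=\zeta^{2k}$ times the term $s$ with its eight arguments raised by a fixed integer, and $h/s=O(|Y|+|Y|^{-1})$.
\end{lemma}

\begin{proof}
Treat $\zeta$ as generic, with $Q_4=-2$ in the ratios of shifts. Let $s_0$ be $s$ with all arguments raised by $d$. For $d$ large, each shift that occurs is $s_0$ times a Laurent polynomial in $Y$ with degrees between $-4d$ and $4d$. For $P$ with degrees between $1-4d$ and $4d-1$, put $h=s_0P(Y)\prod_i\{k-T_i+d\}$. Then
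$$h(k+1)-h(k)=s_0\Big(P(\zeta^2Y)\prod_l\{Q_l-k+d\}-P(Y)\prod_i\{k-T_i+d\}\Big).$$
The terms of degree $\pm(4d+1)$ cancel, because $\sum Q_l-\sum T_i=-2$. Hence, over the rational functions, the shifts of $s$ span a space of dimension at most $(8d+1)-(8d-1)=2$ modulo such differences.

Summation maps this space onto the span of the shifts of $f_0$. That span has dimension at least $2$, since consecutive $q$-Racah polynomials are coprime and of unbounded degree. So the map is injective. The resulting identities specialize to $\zeta=e^{2\pi\ii/r}$ for large $r$.
\end{proof}

\subsection{Pairing with the $b$-$6j$ symbols}

For $\alpha\in\C^6$, form $t_i$ and $q_l$ from $\alpha$ as $T_i$ and $Q_l$ are formed from $j$, except that $q_4=2Q$. Let
$$\mathcal I_b(\alpha)=\int\prod_iS_b(y-t_i)\prod_lS_b(q_l-y)\,dy,$$
along a contour that separates the poles of the two products and is vertical at infinity. The integrand is $O(e^{-2\pi Q|y|})$. The function $\mathcal I_b$ is meromorphic, and has poles only where the contour is pinched, that is, where some $q_l-t_i$ is a pole of $S_b$. The \emph{$b$-$6j$ symbol} is $\mathcal I_b\prod S_b(q_l-t_i)^{-1/2}$. It is analytic in $b$ and invariant under each reflection $\alpha_e\mapsto Q-\alpha_e$ \cite[Propositions 1.2 and 2.3]{MY}; see also \cite{TeV}.

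We use two substitutions. Primes refer to the level $r'=r+2$.
\begin{enumerate}[(I)]
\item $b^2=2/r$ and $\alpha=(j+1)b$, with $j\in\C^6$.
\item $b^2=r'/r$ and $\alpha=(j+1)b-j'/b$, with $j\in\C^6$ and $j'-j\in\Z^6$.
\end{enumerate}

\begin{proposition}\label{pair}
In both cases, $\mathcal I_b$ is the first component of a dual solution $\Phi=(\Phi_0,\Phi_1)$ in $j$. In case (II), it is also the first component of a solution of level $r'$ in $j'$, and we regard each $\Phi_i$ as this two-component solution. Moreover:
\begin{enumerate}[(1)]
\item $\Phi$ has poles only where some $q_l-t_i$ is a pole of $S_b$.
\item A reflection multiplies all components of $\Phi$ by the same factor as $\mathcal I_b$.
\item Suppose $Q_1-T_4\in\{0,\dots,r-2\}$ and, in case (II), $Q_1'-T_4'\in\{0,\dots,r'-2\}$. Then $\langle f,\Phi\rangle=c_r$ in case (I), and $\langle f,\Phi\rangle=c_r(f_0',f_1')$ in case (II). The constant satisfies $|c_r|=r^{O(1)}$ in case (I), and $|c_r|\to1$ in case (II).
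\end{enumerate}
\end{proposition}

\begin{proof}
Put $t(j,k)=\prod\{k-T_i-1\}!\prod\{Q_l-k\}!$. In case (I), with $y=(k+3)b$, the integrand is a constant times $t(j,k)$. In case (II) we have
\begin{equation}\label{three}
S_b\big((x+1)b-x'/b\big)=(-1)^{d(d+1)/2}\,b\,\frac{\{x\}!}{\{x'\}'!}\qquad\text{for }d=x-x'\in\Z.
\end{equation}
For $d=0$ this is the three-term relation of the double sine function, obtained by splitting the cone in the Barnes zeta function into two. The general case follows from the functional equations.

Now put $y=(k+3)b-k'/b$ with $k'-k\in\Z$. Over the eight factors of the integrand, $\sum d$ is constant and $\sum d^2$ is constant modulo $4$. So the integrand is a constant times $t(j,k)s'(j',k')$. In the same way, the product of the four factors $S_b(q_l-t_i)$ belonging to a face is a constant times $\delta_F/\delta'_F$.

The term $t(j,k)$ has the same ratios of shifts as $s(-1-j,-3-k)$. The differences in Lemma \ref{tel} integrate to zero, since they cost only a factor $e^{2\pi b^{\pm1}|y|}$. This proves the first two assertions.

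For (1), compute the second components from edge $1$, and again from edge $4$. Each face avoids one of these two edges, so the two formulas have no new pole in common.

For (2), the factor produced by reflecting an edge depends only on the two faces containing it. So it commutes with \eqref{sys} for the opposite edge, whose coefficients are invariant under this reflection.

For (3), by shifting $j_1$ and $j_1'$ we may assume that $Q_1=T_4$ and $Q_1'=T_4'$. Then $f_0(j-1)=0$ and $f_0(j)=s(j,T_4)$. The second line of \eqref{sys} gives
$$\langle f,\Phi\rangle=-c\,s(j,T_4)\lim\frac{\mathsf A(j)}{\{2j\}}\Phi_0(j-1).$$
Here $\mathsf A(j)$ has a simple zero, and the contour is pinched at $k=T_4$. The product of $s(j,T_4)$ and the six regular factors of $t(j-1,T_4)$ is $1/(\{j+j_5-j_6\}\{j-j_5+j_6\})$. This cancels the remaining factors of $\mathsf A(j)/\{2j\}$. What is left is a constant in case (I), and a constant times $s'(j',T'_4)=f_0'$ in case (II). Its size follows from $S_b(z)\sim1/2\pi z$.

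In case (II) it remains to treat the second component. If $j_1'$ is lowered by one, there is no pinch and the limit vanishes. So the second line of \eqref{sys} at level $r'$ determines the second component from the first, exactly as it does for $f'$.
\end{proof}

\section{The lower bound}\label{secL}

In this section we prove Proposition \ref{lower}, with $b^2=2/r$. We start from an estimate for one $b$-$6j$ symbol.

\begin{lemma}\label{decay}
Let $\Delta$ be a truncated hyperideal tetrahedron with dihedral angles $\theta$. For $\alpha_e=\frac Q2+\frac{\ii l_e}{2\pi b}+O(b)$, with $l$ in a bounded subset of $\mathbb R^6$, the $b$-$6j$ symbol is at most
$$r^{O(1)}\exp\Big(-\frac r{2\pi}\Big(\Vol(\Delta)+\frac12\sum\theta_e|l_e|\Big)\Big).$$
\end{lemma}

\begin{proof}
By reflection we may assume $l\ge0$. The prefactor is bounded. Let $L$ be the function with $L''(x)=2\ii\cot x$ for which $\log S_b(\frac x{\pi b}+\frac b2)=\frac{L(x)}{2\pi\ii b^2}+O(1)$ inside the strip $0<\Rr x<\pi$. On a vertical contour, the integrand has modulus $r^{O(1)}e^{\Ii U/2\pi b^2}$, where
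$$U=\sum_iL\big(\sigma+\ii(y-\tau_i)\big)+\sum_kL\big(\tfrac\pi2-\sigma+\ii(\eta_k-y)\big).$$
Here $0<\sigma<\frac\pi2$, $y$ is real, and $\tau_i,\eta_k$ are linear in $l$. Since $\Rr\cot x>0$ for $0<\Rr x<\frac\pi2$, the function $\Ii U$ is jointly concave in $(y,l)$. It decreases linearly as $|y|\to\infty$.

By \cite{LMSWY}, when $l$ is the length vector of a hyperideal tetrahedron, $U$ has a critical point in this strip. The critical value is $-2\ii$ times the co-volume $\Vol+\frac12\sum\theta_el_e$, whose gradient is $\theta/2$. Take the contour through the critical point for $\Delta$. Then $\max_y\Ii U$ is concave in $l$, so it lies below its tangent plane at the lengths of $\Delta$. That is the stated bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Subdivide Kojima's decomposition \cite{Ko} of $M$ into hyperideal tetrahedra, inserting flat tetrahedra where two subdivisions of a face disagree. Use the presentation (P1) for this triangulation. Perturb the angles of the flat tetrahedra to those of genuine hyperideal ones. The angle sums at the edges are then as close to $2\pi$ as we wish, and the total volume is at least $\Vol(M)$.

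The vector $\mathbf F_r$ has commuting transfer matrices $U_e$ for the shifts $n_e\mapsto n_e+2$. Consider the row vector
$$\Psi=\prod_e\frac{\sin\pi(n_e-r/2)}{\{n_e\}}\prod_F\delta_F^{-1}\bigotimes_B(\Phi_1,-\Phi_0).$$
By Proposition \ref{pair}, it satisfies $\Psi(n+2e)U_e=\Psi(n)$ and is invariant under each reflection $n_e\mapsto r-n_e$. Also, $\Psi\mathbf F_r$ is a nonzero constant of size $r^{O(1)}$ on the colorings near $n=r/2$.

Let $K$ be a large constant and put $x_e=\Rr n_e-r/2$. On the tube $|x_e-K|\le4$, $\Psi$ is holomorphic and the wall factors that we use below are at least $r^{-1}$ in modulus. The sine grows like $e^{r|l_e|/2}$, where $|l_e|=|\log|X_e||$, and this is cancelled by the angle sum $2\pi$ in Lemma \ref{decay}. So on any fixed compact part of the torus $X\in(\C^*)^E$, the vector $\Psi$ and any fixed number of its derivatives are at most $e^{-(v-\delta/2)r}$ on the tube.

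Let $H$ be a smooth function that rises from $0$ to $1$ on $[K,K+1]$, and let $\chi(x)=H(x+2)-H(x)$. For $I\subset E$ define a form on the torus, supported in the tube, by
$$\eta_I=\Psi\prod_{e\notin I}\chi(x_e)\bigwedge_{e\in I}\bar\partial H(x_e).$$
Let $\mathsf T_e\eta=\eta(n+2e)U_e$, and let $d$ be the Koszul differential of the commuting operators $\mathsf T_e-1$. Collect the $\eta_I$ with $|I|=p$ into $\eta_p$. With suitable signs, $\bar\partial\eta_p=d\eta_{p+1}$.

The torus is Stein. So, starting from the top degree, we can solve
$$\bar\partial\beta_p=\eta_p-d\beta_{p+1}\quad(p=|E|,\dots,1),\qquad\text{and put}\quad c=\eta_0-d\beta_1.$$
The row vector $c$ is holomorphic. At each step we first divide by a product of wall factors, solve, and multiply back. Since $d$ uses up only a bounded number of wall factors, we can keep $\beta_1$ divisible by any fixed product of them. By the open mapping theorem for $\bar\partial$, we get $|c|\le r^{O(1)}e^{-(v-\delta/2)r}$ on any given compact set.

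For any row vector $\beta$ on the torus, let $J(\beta)=\sum_j\beta\,\mathbf F_r$. The recursion for $\mathbf F_r$ can fail only where a wall factor vanishes, so $J(d\beta_1)=0$. Since the translates of $\chi$ by $2\Z$ sum to one, $J(c)=J(\eta_0)=\Psi\mathbf F_r$.

It remains to make $c$ an even function of $\lambda$. We average it over two groups that preserve the matrices $U_e$.

The first is generated by the reflections $X_e\mapsto X_e^{-1}$. Near $X=1$, multiplying $f$ by $\sqrt\delta$ replaces both $\mathsf A$ and $\mathsf C$ in \eqref{sys} by $\sqrt{\mathsf A\mathsf C}$, and in this form the system is visibly invariant. Each $\delta_F$ is the product of the square roots from its two sides. So the $U_e$ are equivariant, and $J$ has the same value on all reflections of $c$.

The second consists of the sign changes $X_e\mapsto\tau_eX_e$ with product $1$ on every face, acting on the $\gamma_B$ according to their degrees. By \eqref{sys}, $\tau$ multiplies the transfer matrix of an edge in a block by the sign of the opposite edge. Around an edge of the triangulation these signs have product $1$, so $\tau$ preserves $U_e$. Hence $J(\tau c)=J(\tau\eta_0)$. If $\tau\ne1$, then on the support of $\tau\eta_0$ some face has two colors near $0$ or $r$ and one near $r/2$. This is inadmissible, so $J(\tau c)=0$.

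The average of $c$ is therefore an entire insertion, and $|Z_r|$ has size $r^{O(1)}$ on it. Its monomials have degree zero, so they are even. Normalizing it and using Cauchy's estimates completes the proof.
\end{proof}

\section{Changing the level}\label{secR}

In this section we use the presentation (P2), and $r'=r+2D$. Write $n=rx$ and $n'=n+2m$, with $x\in\C^E$ and $m\in\Z^E$. Put
$$\xi=Dx-m,\qquad x'=n'/r'=x-2\xi/r',\qquad\lambda(x)=-2\cos2\pi x.$$
A \emph{wall form} is one of the linear forms $2x_e$ and $x_a\pm x_b\pm x_c$, where $(abc)$ is a face. We say that $m$ is \emph{matched} at $x_0$ if $\ell(m)=D\ell(x_0)$ for every wall form $\ell$ with $\ell(x_0)\in\Z$. Fix $D$ divisible by all nonzero minors of the matrix of wall forms. Then every $x_0$ has a matched $m$.

Let $\mathcal W$ be the group generated by the integer translations and the sign changes of the coordinates of $x$. It acts on $m$ in such a way that $\xi$ is unchanged by translations and changes sign with $x$.

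\begin{proposition}\label{level}
Let $m$ be matched at $x_0$. There are entire functions $\chi_r(x)$ and entire row vectors $k_r(x)$ with the following properties. They converge locally uniformly as $r\to\infty$, and are uniformly $O(e^{-|x|^2})$ where $\Ii x$ is bounded. For a polynomial $a(\lambda)$ put
$$h_r(\lambda(y))=\sum_{x'\in\mathcal Wy}\chi_r(x),\qquad z_r[a](\lambda(y))=\sum_{x\in\mathcal Wy}a(\lambda(x'))\,k_r(x),$$
where the sums run over the elements of $\mathcal W$. Then
\begin{equation}\label{rec}
Z_{r'}(h_ra)=\frac{\kappa_{r'}}{\kappa_r}Z_r(z_r[a]).
\end{equation}
The limit $h$ of $h_r$ is nonzero at $\lambda(x_0)$.
\end{proposition}

Let $z=\lim z_r[1]$. This is a function of the $\lambda_e$ and $\gamma_B$, so it can be evaluated at a character $\sigma$ of $N$. The second result of this section bounds its value.

\begin{proposition}\label{eig}
For one of the orientations of $N$, the following holds. If $\lambda(\sigma)=\lambda(x_0)$, then there is a matched $m$ for which
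$$|z(\sigma)|\le|h(\sigma)|\,e^{D\Vol(\sigma)/2\pi}.$$
\end{proposition}

\subsection{Proof of Proposition \ref{level}}

The proof rests on a kernel that carries $\mathbf F_r$ to $\mathbf F_{r'}$.

\begin{lemma}\label{kernel}
There is a $\mathcal W$-invariant matrix $K(x,m)$, meromorphic in $x$, such that:
\begin{enumerate}[(1)]
\item Its poles have bounded order. They lie on hyperplanes $\ell(x)=p+i/r$, where $\ell$ is a wall form, $p,i\in\Z$, $\ell(m)\ne Dp$, and $|i|\le C_m(1+|p|)$.
\item $\mathbf F_{r'}(j')=K(x,m)\mathbf F_r(j)$ whenever $j$ and $j'$ are admissible and $x$ lies on none of these hyperplanes.
\item Shifting $m$ multiplies $K$ by transfer matrices of level $r'$.
\item $K$ converges as $r\to\infty$, away from the hyperplanes $\ell(x)\in\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For one step $r\mapsto r+2$ and one block, take the matrix $f\mapsto c_r^{-1}\langle f,\Phi\rangle$ of case (II). Compose $D$ such steps. Since $\langle f,\Phi\rangle$ is invariant under shifts of $j$, the composite does not depend on the intermediate colors. Define $K$ as the tensor product of these composites, multiplied by the ratios of the scalar factors in \eqref{sum} at the two levels. Then (3) is clear.

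For a single step, $2\alpha-Q=nb-n'/b=2\xi/b$. Hence each $q_l-t_i$ equals $Q/2\pm\ell(\xi)/b$ for a wall form $\ell$. By \eqref{three}, $\delta_F'/\delta_F$ is also a function of $\xi$. A direct calculation shows that the remaining scalar ratios are $\mathcal W$-invariant. So translation invariance follows, and reflection invariance follows from Proposition \ref{pair}(2) and the symmetry of the $b$-$6j$ symbol. Since $b\to1$, we get (4), after multiplying by phases along a subsequence if necessary. In fact the constants $c$ and $c_r$ are explicit and converge, so no subsequence is needed.

For a single step, the poles of $\Phi$ and of $\delta_F'/\delta_F$ lie at
$$\pm\ell(\xi)=k+k'+1+(2k+1)/r,\qquad k,k'\ge0.$$
This gives the location of the poles in (1), except for the condition $\ell(m)\ne Dp$. Suppose that $\ell(m)=Dp$. Treat the six colors of a block as independent variables, and choose the intermediate colors so that each step contributes $p$ to $\ell(m)$. Then $\ell(\xi)$ is near $0$ at every step when $\ell(x)$ is near $p$, so there is no pole there. The ratio $\{n'_e\}'/\{n_e\}$ is likewise regular where $\xi_e=0$.

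Finally, Proposition \ref{pair}(3) gives the identity in (2) for each block, as an identity of meromorphic functions on a hyperplane. At admissible colors both Racah sums are holomorphic on this hyperplane. So the identity persists wherever $K$ is regular.
\end{proof}

\begin{proof}[Proof of Proposition \ref{level}]
Let $E_r(x)$ be the product of Weierstrass factors of genus $2$, centered at $x_0$, that vanishes on the hyperplanes of Lemma \ref{kernel}(1) to order greater than that of the poles. We take $C_m$ large. Since $m$ is matched, $E_r$ converges to a function that is nonzero at $x_0$.

On a horizontal strip, both $E_r$ and $E_rK$ are at most $e^{C(1+|x|)^3}$. For the latter, use $\mathcal W$-invariance and Lemma \ref{kernel}(3) to write $K(x,m)$ as a product of $O(|x|)$ transfer matrices and a value of $K$ on a fixed compact set. The logarithms of their denominators have bounded averages over unit balls, and $\log\|E_rK\|$ is subharmonic. Put
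$$\chi_r=E_r\prod_ee^{-(x_e-x_{0e})^4}\,\frac{\sin\pi(x_e-x_{0e})}{x_e-x_{0e}}\,\sin\pi(x_e+x_{0e}),$$
omitting the last sine when $2x_{0e}\in\Z$. Let $k_r$ be the first row of $\chi_rK(\cdot,m)$. The limit of $\chi_r$ vanishes on $\mathcal Wx_0$ except at $x_0$. Hence $h(\lambda(x_0))\ne0$, and $z/h$ at $\lambda(x_0)$ is the first row of $\lim K(x_0,m)$.

Both sides of \eqref{rec} are sums over $x\in\frac1r\Z^E$. A point on the zero set of $E_r$ contributes to neither side. At any other point,
$$r'(\ell(x')-p)=r(\ell(x)-p)-2(Dp-\ell(m))$$
shows that $\ell(x)-p$ and $\ell(x')-p$ have the same sign, for all wall forms $\ell$ and all integers $p$. So one element of $\mathcal W$ moves $x$ and $x'$ to colorings of the two levels, or neither can be so moved. These colorings are admissible together. The two contributions agree by Lemma \ref{kernel}(2).
\end{proof}

\subsection{Proof of Proposition \ref{eig}}

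We need to compute volumes block by block, also at reducible characters. Call a point of $\mathcal Y$ \emph{generic} if its faces are irreducible and all $\lambda_e\ne\pm2$. Let $\Delta_\theta$ be the hyperideal tetrahedron with small positive dihedral angles $\theta$ and edge lengths $l$. Its double along the hexagons is a block with cone angles $2\theta$. This gives a totally real slice $X_e=e^{\ii\theta_e}$ of $\mathcal Y$, and the mirror image gives the other sheet.

\begin{lemma}\label{vol}
There is a continuous function $\mathsf w$ on $\mathcal Y$ such that $\Vol(\sigma)=\sum_B\mathsf w(\sigma|_B)$ for every character $\sigma$ of $N$. On the slice, $\mathsf w=2\Vol(\Delta_\theta)$. At generic points,
$$d\mathsf w=\sum_e\big(\log|L_e|\,d\arg X_e-\log|X_e|\,d\arg L_e\big),$$
where $L_e$ is the analytic continuation of $e^{-l_e}$.
\end{lemma}

\begin{proof}
A block is the union of two ideal octahedra, and each face is the union of two ideal triangles \cite{CT}. Given a representation and a fixed point in $\mathbb P^1$ for each edge, add the signed volumes of the octahedra. Summing over the blocks gives $\Vol(\sigma)$, for any choice of the fixed points; see \cite{Du}.

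Cone the octahedra from interior points. The volume of a simplex with at most two ideal vertices is continuous. So the only discontinuous terms are the cones over the faces. Let $a,b,c$ be the fixed points of the boundary holonomies $g_a,g_b,g_c$ of a face, with $g_ab=g_c^{-1}b$. Up to a continuous term, its cone is
$$[\infty,a,b,c]+[\infty,a,c,g_ab],$$
where brackets denote ideal volumes and $\infty$ is a generic point. By the five-term relation, this is a signed sum of $[\infty,a,b,g_ab]$, $[\infty,c,b,g_c^{-1}b]$ and $[a,b,c,g_ab]$. Their cross-ratios are $\sqrt{g_a'(a)g_a'(b)}$, the same expression for $g_c^{-1}$, and a monomial in the eigenvalues. These are continuous. We use them to define the face terms at degenerate configurations. The change cancels between the two sides of each face, so the total is still $\Vol(\sigma)$. If $g_a$ is central, the resulting volume of the block does not depend on $a$.

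Let $\mathsf w$ be the average of this volume over a choice of fixed points and the opposite choice. Glue two copies of the block by the reflections of the faces in their seams, which exchange the fixed points. At a generic point, $2\mathsf w$ is the volume of a representation of the resulting manifold, so it does not depend on the choice. It follows that $\mathsf w$ is continuous and invariant under conjugation, and hence descends to $\mathcal Y$.

On the slice, this manifold is a cone manifold made of four copies of $\Delta_\theta$. Its meridians and longitudes have eigenvalues $\pm X_e$ and $\pm L_e$. The formula for $d\mathsf w$ is then Hodgson's variation formula for the volume \cite[Section 4.5]{CCGLS}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{eig}]
First consider one block, normalized by $\sqrt\delta$, with $\theta=2\pi x-\pi$ small and positive. All terms of the Racah sum are positive. Laplace's method gives
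$$\sqrt\delta f_0=r^C\big(a(x)+o(1)\big)e^{rV(x)/2\pi},\qquad V=\Vol(\Delta_\theta),$$
locally uniformly, with $a$ continuous and positive \cite{Co,CM}. By the Schl\"afli formula, the ratio of consecutive values tends to $e^{\partial_eV/\pi}=L_e$. So $f_1/f_0$ tends to the value of $\gamma$ on one sheet over the slice. We orient $N$ so that this is the sheet of Lemma \ref{vol}.

The ratio of the values at levels $r'$ and $r$ tends to
$$\mu=e^{DV/\pi}\prod_eL_e^{-\xi_e}.$$
Thus $(1,\gamma)$ is an eigenvector of the limit kernel with eigenvalue $\mu$, and of the limit transfer matrices with eigenvalues $L_e$. On the slice, $d\log\mu=-\sum\xi_e\,d\log L_e$. All of this continues analytically to the generic points of $\mathcal Y$. Comparing differentials with Lemma \ref{vol}, and values on the slice, we get
$$\log|\mu|=\frac D{2\pi}\mathsf w-\sum_e\Rr\xi_e\log|L_e|.$$

Now take the product over the blocks. The ratio of the factors $\{n_e\}$ tends to $1$. The ratio of the factors $u(j_e)$ tends, up to sign, to $e^{\pi\ii(Dx_e^2-2x_e\xi_e)}$, whose modulus is $|X_e|^{-\Rr\xi_e}$. So if $\mu_m$ denotes the first row of $\lim K(x,m)$, evaluated at $(1,\gamma_B)$, then off the wall hyperplanes
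\begin{equation}\label{mu}
\log|\mu_m|=\frac D{2\pi}\sum_B\mathsf w-(D\Rr x-m)\cdot\log|\mathbf L|.
\end{equation}
Here $\mathbf L$ is an algebraic function of $X$ that does not depend on $m$.

The matched vectors at $x_0$ form a lattice in an affine space containing $D\Rr x_0$. So $D\Rr x_0$ is a convex combination of matched vectors. Take the same combination of \eqref{mu}, and let $x\to x_0$ along a generic line, with the $\gamma_B$ tending to their values at $\sigma$. The last term is $O(|x-x_0|\log|x-x_0|)$. Each $\mu_m$ tends to the corresponding $z(\sigma)/h(\sigma)$. By Lemma \ref{vol}, the convex combination of the numbers $\log|z(\sigma)/h(\sigma)|$ is $D\Vol(\sigma)/2\pi$. One of them is at most this value.
\end{proof}

\section{The upper bound}\label{secU}

To prove Proposition \ref{upper}, we pass through infinite cyclic covers until the holonomy factors through a free group. We then compare the result with a cover of the figure-eight knot complement.

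\subsection{Towers of cyclic covers}

In this subsection, a \emph{complex} is a finite complex, possibly disconnected, with a map to $N$. A \emph{window} for $\phi\in H^1(K;\Z)$ is a finite subcomplex of the $\Z$-cover defined by $\phi$.

We define \emph{good} complexes by transfinite induction. A complex is good of rank $0$ if, on each component, the homomorphism to $\pi_1N$ factors through a free group. It is good of rank at most $\alpha$ if it has a class all of whose windows are good of rank less than $\alpha$. A complex that maps over $N$ to a good complex is good, with no larger rank. So goodness can be tested on large windows. Closed surfaces are good.

\begin{proposition}\label{good}
The manifold $N$ is good.
\end{proposition}

A pair $(G,R)$ is \emph{harmless} if $K\cup_RG$ is good for every good $K$ and every map $R\to K$ over $N$. Adding edges is harmless, and so is a succession of harmless attachments. A class in $H^1(G;\Z)$ is \emph{useful} if it has arbitrarily large windows that are harmless relative to the preimage of $R$. The main step toward Proposition \ref{good} is the following criterion.

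\begin{lemma}\label{legs}
Let $G$ be connected. Suppose that $R$ has $k\ge1$ components, called legs, each with nontrivial image in $\pi_1N$. Suppose that every nonzero class on $G$ is useful. If $H^1(G;\mathbb Q)\to H^1(R;\mathbb Q)$ is not injective, or has corank at most $k-1$, then $(G,R)$ is harmless.
\end{lemma}

\begin{proof}
A nonzero class that vanishes on $R$ extends by zero to $K\cup G$, and its windows are good. So assume that the corank is at most $k-1$.

Consider a complex $K$ with finitely many legs mapped to it. Say that it has \emph{depth} $0$ if it is good and has no legs. Say that it has depth at most $\alpha$ if, for some class, every window, together with the compact lifts of legs that it contains, has depth less than $\alpha$. Every good $K$ has a depth. This follows by induction on the rank, since the derived series of a free group has trivial intersection. We prove by induction on the depth $\alpha$ that attaching copies of $G$, called \emph{pieces}, along the legs gives a good complex.

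Let $\phi$ be the class from the definition of depth. For each piece we choose a nonzero $\tau\in\mathbb Q^k$ such that the classes $\tau_i\phi|_{R_i}$ extend over the piece. If $\phi$ vanishes on some legs, take $\tau_i=1$ on those legs and $\tau_i=0$ on the others. Otherwise use the bound on the corank. Call the legs with $\tau_i\ne0$ \emph{upper}. Note that $\phi$ is nonzero on every other leg.

Consider the incidence graph of the pieces and the components of $K$, and its universal abelian cover. This is reached by finitely many $\Z$-covers, so it suffices to treat its finite parts. There we can assign an integer level and a nonzero scalar $\mu$ to each component of $K$, so that for each piece:
\begin{itemize}
\item the upper legs lie on one level, where $\mu$ is proportional to $\tau$;
\item the other legs lie one level lower.
\end{itemize}
Let $K_t$ consist of the levels up to $t$ and the pieces attached only to them. After scaling, $K_t$ has a class $\phi_t$ that equals $\mu\phi$ on level $t$ and vanishes on $K_{t-1}$. We take it to be zero on the pieces on whose legs it vanishes.

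We show by induction on $t$ that all windows for $\phi_t$ are good. The pieces on which $\phi_t\ne0$ contribute harmless attachments, which we discard. What remains is a window $W$ over level $t$, some copies of $K_{t-1}$, and the pieces on which $\phi_t=0$. With the upper legs of these pieces, $W$ has depth less than $\alpha$. With their other legs, $K_{t-1}$ has depth at most $1$, by means of $\phi_{t-1}$. If $\alpha\ge2$, the induction on depth applies. If $\alpha=1$, then $\phi$ is nonzero on every leg, so no piece remains and $W$ is good.
\end{proof}

\begin{proof}[Proof of Proposition \ref{good}]
First let $S$ be a connected orientable $\pi_1$-injective surface, attached along $R\subset\partial S$, and not a disc attached along its whole boundary. We claim that this is harmless. The closed case is clear. If $R\ne\partial S$, then $S$ collapses onto the union of $R$ and a graph. If $R=\partial S$, the windows of any nonzero class have free boundary, so the class is useful. Lemma \ref{legs} applies, since either $S$ has positive genus, or it has $k\ge2$ boundary circles and the corank is $1$.

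Next let $G$ be a connected taut sutured manifold that is $\pi_1$-injective in $N$. We claim that $(G,R_-)$ is harmless. We use two results of Gabai. Every nonzero class is dual to a groomed surface giving a taut decomposition \cite[Lemma 0.7]{Ga2}. There is a well-ordered complexity that does not increase under taut decompositions, and that decreases under a homologically nontrivial one when $G$ is not a product and has no essential product discs or annuli (\cite[Section 4]{Ga1}, \cite[Section 3]{FK}).

We induct on this complexity. Products are harmless. Decomposing along product discs and annuli does not change the fundamental groups after attachment, so we may assume that there are none. Then the components of $R_-$ are incompressible and are not discs. Both $R_-$ and $R_+$ are nonempty, since $N$ is atoroidal.

Let $S$ be a groomed surface dual to a nonzero class, and let $G'$ be the result of the decomposition. A large window is built from the preimage of $R_-$ by attaching one copy of $S$, and then copies of $G'$ one after another, each along its $R_-$. By the first paragraph and the induction, it is harmless. So every nonzero class is useful.

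Now $\chi(G,R_-)=0$ and $H^3(G,R_-)=0$. If restriction to $R_-$ is injective on $H^1$, then $H^1(G,R_-)$ has rank $k-1$, and hence so does $H^2(G,R_-)$. Lemma \ref{legs} proves the claim.

Finally, let $S\subset N$ be a connected nonseparating norm-minimizing surface. The windows of its dual class are built from $S$ by attaching copies of the taut sutured manifold obtained by cutting $N$ along $S$. So they are good.
\end{proof}

\subsection{Layered triangulations}

Let $v_3$ be the volume of the regular ideal tetrahedron. Let $S$ be a punctured surface with a sequence of $F$ flips of ideal triangulations, regarded as a decomposition of $S\times I$ into $F$ tetrahedra. Let $\Theta$ be a colored ribbon graph in the double of $S\times I$ that passes between the two halves only through $S\times\{0\}$.

For each of the $2F$ tetrahedra $\Delta$, let $a_\Delta$ be the largest color in $\Delta$. Let $k_\Delta$ be the number of crossings, critical points, coupons and endpoints in a diagram of $\Theta\cap\Delta$. Put $|\Theta|=\sum k_\Delta^2a_\Delta$. We assume that each coupon has bounded valence, and has norm at most $C^{a_\Delta}$ as an operator on tensor powers of $\C^2$.

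\begin{lemma}\label{layer}
If $|\Theta|=O(r)$, then $|Z_r(\Theta)|\le r^{O(1)}\,C^{|\Theta|}\,e^{rFv_3/2\pi}$, with $C$ independent of $S$ and $F$.
\end{lemma}

\begin{proof}
Cutting along $S\times\{1\}$ makes $\Theta$ an element $x$ of the skein algebra of $S$. We first bound its quantum trace \cite{BW1} in the last triangulation, in the norm $\|\cdot\|$ given by the sum of the moduli of the coefficients.

Build $x$ outwards from $S\times\{0\}$, adding one tetrahedron and its mirror image at a time. Attach the loose ends on each triangle, with states, to a side that is not the next one to be flipped. Each partial graph then has a quantum trace in the tensor product of the triangle algebras.

Adding the tangles in a tetrahedron multiplies the norm by at most $C^{k_\Delta^2a_\Delta}$. Indeed, a crossing of two cables of width $a$ has norm at most $(1+C/r)^{a^2}\le C^a$. The entries of a Jones--Wenzl projector are inverse quantum binomial coefficients up to phases, so its norm is also at most $C^a$.

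By the naturality of the quantum trace \cite{BW1}, a flip acts as follows. The coefficient of each monomial in the side variables is a Laurent polynomial in the diagonal variable $Y$. After a monomial substitution, it is multiplied or divided by $O(r)$ consecutive factors $1+\zeta^{2i+1}Y^{\pm1}$. The integral of $\log|1+e^{\ii t}|$ over any interval lies in $[-2v_3,2v_3]$, and the step here is $4\pi/r$. So on $|Y|=1+1/r$, this product and its inverse are at most $r^{O(1)}e^{rv_3/2\pi}$. All degrees are $O(r)$. By Cauchy's formula, the flip multiplies the norm by at most this amount. Hence $\|x\|$ satisfies the stated bound.

Now $Z_r(\Theta)$ is a combination, with coefficients of size at most $r^{O(1)}$, of the traces of $x$ on the TQFT spaces of $S$ with colored punctures. These have dimension $r^{O(1)}$. So it suffices to show that the eigenvalues of $x$ on them are $O(\|x\|)$.

Let $\mathcal Z$ be the coordinate ring of the character variety of $S$. By \cite{BW2}, threading by the Chebyshev polynomial $T_r$ embeds $\mathcal Z$ in the center of the skein algebra, and the quantum trace maps it into the ring $\mathcal T_0$ of $r$-th powers in the quantum torus. The skein algebra is a domain that is finite over $\mathcal Z$ \cite{AF}, and $\mathcal Z$ is normal. So the minimal polynomial $P$ of $x$ has coefficients in $\mathcal Z$.

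The map from the torus $\operatorname{Spec}\mathcal T_0$ to the character variety is dominant and generically finite. Over a generic character, each root of $P$ is therefore an eigenvalue of multiplication by $x$ on a fiber of the quantum torus. Over a fixed compact subset of $\operatorname{Spec}\mathcal T_0$, these eigenvalues are $O(\|x\|)$, because $x$ has degree $O(r)$ and the generators are $r$-th roots of the coordinates.

On the TQFT spaces, $T_r$ of every simple curve acts by $-2$. So $\mathcal Z$ acts through a character that does not depend on $r$. Choose a fixed analytic disc through this character whose boundary is generic. By the maximum principle, the roots of $P$ at the center are $O(\|x\|)$.
\end{proof}

\subsection{Proof of Proposition \ref{upper}}

\begin{proof}
In this proof $C$ depends only on $N$ and the curves, unless subscripts show otherwise.

\emph{Step 1: a tensor network.} A word lies near the union of the curves, which is a fixed graph. Along each edge of this graph, decompose the cable into irreducibles, one strand at a time. For $|w|\le r/10$, the Clebsch--Gordan coefficients have modulus at most $1$. So $Z_r(w)$ is a sum of at most $C^{|w|}$ invariants of colored graphs $\mathcal G$, with colors at most $|w|$ and coupons of norm at most $C^{|w|}$. It suffices to bound $Z_r(\mathcal G)$.

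Fix a geodesic triangulation of $N$. By \cite{TV}, $|Z_r(\mathcal G)|^2$ is, up to a factor $r^{O(1)}$, the Turaev--Viro state sum with $\mathcal G$ and its mirror image inserted. This is a contraction of tensors, one for each tetrahedron, with entries at most $e^{Cr}$. There is one index for each face, and it takes $r^{O(1)}$ values. The sum is invariant under subdivision. For a region with boundary, it computes $Z_r$ of the double, with a spin network on the boundary determined by the open indices.

Let $P$ be a finite complex of copies of the tetrahedra, with some faces left open. Let $\|P\|$ be the largest modulus of its contraction over all values of the open indices. Opening more faces decreases $\|P\|$ by at most a factor $r^{O(1)}$. A class $\phi$ on the dual $2$-complex writes the contraction as the trace of a matrix $T$ of size $r^{O(1)}$. The window $P_m$ made of $m$ fundamental domains gives the entries of $T^m$. Comparing both with the spectral radius of $T$, we get
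\begin{equation}\label{transfer}
\|P\|^m\le r^{O(1)}\|P_m\|.
\end{equation}
The number of newly opened faces is bounded independently of $m$.

\emph{Step 2: a map to the figure-eight knot complement.} Choose $h$ large, then $m$ large, and then $\eta$ small. Let $M_m=\Lambda\backslash\mathbb H^3$ be the $m$-fold cyclic cover of the figure-eight knot complement. It has a layered triangulation by $2m$ regular ideal tetrahedra. The \emph{height} of a point is its distance into the cusp.

By Proposition \ref{good} and induction on the rank, finitely many long windows lead to a complex $P'$ in which the proportion of open faces is less than $\eta$, and whose holonomy factors through a finitely generated free group $\mathsf F$. This group acts on $\Lambda\backslash PSL_2(\C)$, preserving the Haar probability measure. Take a large random sample $\Omega$ from this space. For each generator, the sample and its translate are nearly equally distributed, so they can be matched. This gives an action of $\mathsf F$ on $\Omega$ that approximates the true action as closely as we wish, on all but a small proportion of the points.

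Any cocycle on a graph with values in a finite group $\Pi$ can be made trivial on most edges by passing to windows. Indeed, let $g$ be its most frequent nontrivial value. Pass to the $\Z$-cover defined by the indicator of the edges labeled $g$, and change gauge by the powers of $g$. The proportion of nontrivial edges is multiplied by at most $1-1/|\Pi|$, and we repeat. Apply this to the rose of $\mathsf F$ and its permutation action on $\Omega$. Pull the windows back to $P'$, and take $|\Omega|$ copies of the result.

Each tetrahedron is now labeled by a point of $\Omega$, which defines an isometric immersion of it into $M_m$. Open the faces across which the immersions differ by more than $\eta$. We obtain a complex $P$ of some degree $d$ over $N$, in which a proportion at most $C\eta$ of the faces is open. By \eqref{transfer},
\begin{equation}\label{power}
|Z_r(\mathcal G)|^{2d}\le r^{O(1)}\|P\|.
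\end{equation}
Choose an image for each vertex and straighten. Away from the open faces, this gives a piecewise projective local homeomorphism $\varphi:P\to M_m$. It is $(1+C\eta)$-bi-Lipschitz, and its image is nearly equidistributed. In particular, for $t\le h+1$, at most $Ce^{-2t}d$ tetrahedra reach height $t$.

\emph{Step 3: a layered region.} Truncate $M_m$ at height $h$, and cut it along a fiber. Cut the resulting product along two vertical discs to get a ball $\mathsf B$. Let $Y\subset P$ be the union of the lifts of $\mathsf B$ that are far from the open faces. The gluings of these lifts are two partial permutations. Extending them to permutations embeds $Y$ in $S\times I$, where $S$ is a finite cover of the punctured torus, and $Y$ is obtained from $S\times I$ by cutting along discs. So $Z_r$ of a graph in the double of $Y$ can be computed in the double of $S\times I$, up to a factor $r^{O(1)}$. Comparing volumes, the number $F$ of flips satisfies
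$$Fv_3\le(1+Ce^{-2h}+C_h/m+C\eta)\,d\,\Vol(N).$$

The tetrahedra of $P$ that are not in the interior of $Y$ are of three kinds. At most $Ce^{-2h}d$ reach height $h$. At most $C_hd/m$ meet the fiber. At most $C_{h,m}\eta d$ are near an open face. Inside each of them, $\partial Y$ is semialgebraic, of complexity at most $C$, $C_h$ and $C_{h,m}$ respectively. Subdivide so that $Y$ is a subcomplex, with the same kinds of bounds on the number and the complexity of the new simplices.

Bound the tensors outside $Y$ by $e^{Cr}$. This gives
$$\|P\|\le r^{O(1)}e^{\epsilon_0dr}\max|Z_r(\Theta)|,$$
where $\epsilon_0=C\big(h^Ce^{-h}+C_h/m+C_{h,m}\eta\big)$. Here $\Theta$ consists of the lifts of $\mathcal G$, their mirror images, and a spin network on $\partial Y$. Slide the points where $\Theta$ crosses $\partial Y$ to the bottom fiber along a spanning forest of the network, fusing parallel strands as they meet. This adds one strand along each edge of the forest on each side, and costs $e^{Cr}$ per edge. Lemma \ref{layer} now applies.

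\emph{Step 4: the size of $\Theta$.} The part of $\Theta$ in a tetrahedron of $P$ at height $t$ is one-dimensional and of bounded complexity. So it meets at most $Ce^t$ ideal tetrahedra. The part of an ideal tetrahedron below height $t$ meets at most $C(1+t)$ tetrahedra of $P$, so its diagram has $k_\Delta\le C(1+t)^C$. The lifts of $\mathcal G$ therefore contribute at most
$$C|w|\,d\sum_t(1+t)^Ce^te^{-2t}\le C|w|\,d$$
to $|\Theta|$. The ideal tetrahedra that meet the strands along $\partial Y$ contribute at most $\epsilon_0dr$, by the same count at $t=h$ and the bounds for the other two kinds.

Combining \eqref{power} with Lemma \ref{layer}, we get
$$|Z_r(\mathcal G)|\le r^{O(1)}C^{|w|}e^{(v+C\epsilon_0)r}.$$
The constant $C$ does not depend on $h$, $m$ or $\eta$, and $\epsilon_0$ can be made arbitrarily small.
\end{proof}

\section{Asymptotics of the Turaev--Viro invariants}

\subsection{Proof of Theorem \ref{remove}}

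Stabilize $\Sigma$ so that it also contains the curves $\lambda_e,\gamma_B$ of a presentation (P2), disjointly and with their framings. Add curves so that they generate the skein algebra of $\Sigma$ \cite{Bu}.

Orient $N$ as in Proposition \ref{eig}, and call the lifts of the holonomy \emph{geometric}. They are isolated reduced points of the character scheme, by Weil rigidity. The volume takes finitely many values on characters, and equals $\Vol(N)$ only at the geometric ones \cite{Du}. So there is an even polynomial $\beta(\lambda)$ that represents the idempotent of $\Sk_1(N)$ equal to $0$ at the geometric characters and to $1$ elsewhere. We allow $\beta$ as an extra letter in words, and do not count it in $|w|$.

The proof uses the relations of $\Sk_1(N)$ in the following form.

\begin{lemma}\label{rel}
Let $P$ be a fixed noncommutative polynomial in the curves that vanishes in $\Sk_1(N)$. Let $w_1w_2$ be a word with at most $\epsilon r$ letters. Then $Z_r(w_1Pw_2)$ is a combination of values $Z_r(w')$, whose coefficients have total modulus at most $C\epsilon$ for large $r$. Each $w'$ is obtained from $w_1w_2$ by deleting at most one letter and inserting at most $C$ curves. If $P$ and $w_1w_2$ are even, so is $w'$.
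\end{lemma}

\begin{proof}
The skein module of $N$ is the quotient of the skein algebra of $\Sigma$ by the two one-sided ideals defined by the handlebodies. So
$$P=\sum a_iu_i+\sum u_i'a_i'+(A-1)P',$$
where $Z_r(a_i\,\cdot)=Z_r(\cdot\,a_i')=0$. Move $a_i$ to the left end of the word and $a_i'$ to the right end. Each commutator with a letter is $A-1$ times a fixed polynomial, and $|A-1|\le\pi/r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{remove}]
Fix a large level $r_0$, and consider levels $r_0/2\le r\le r_0$. By Proposition \ref{upper}, a word with $i$ letters $\beta$ and of small length relative to $r$ satisfies
$$|Z_r(w)|\le C_1^{|w|+i}\,\omega\,e^{vr},\qquad\omega=e^{o(r_0)}.$$
For monomial insertions this holds in all degrees. We take $C_1$ larger than twice the modulus of every curve at the geometric characters.

Give each $\lambda_e$ the weight $\rho=2C_1$. Let $\mathcal B$ be the Banach algebra of series $a=\sum a_k\lambda^k$ with $\|a\|=\sum|a_k|\rho^{|k|}<\infty$. Every other curve equals a polynomial in $\lambda$ in $\Sk_1(N)$. Give it a weight that is at least $\rho$ and at least four times the norm of this polynomial. The weight $W(w)$ of a word is the product of the weights of its curves.

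Below, $\epsilon$ is small, and constants $C$ do not depend on it. We choose $\epsilon'\ll\epsilon$ such that the words with $|w|\ge\epsilon r_0/2$ and $i\le\epsilon'r_0$ satisfy
$$|Z_r(w)|\le W(w)\,200^{-\epsilon'r_0}\omega e^{vr}.$$
We call such words \emph{negligible}. Let $M_r(i)$ be the maximum of $|Z_r(w)|/W(w)$ over the words with $|w|\le\epsilon r_0$ and exactly $i$ letters $\beta$. For $k\le\epsilon'r_0$ put
$$N_r(k)=\max\Big\{\omega,\ \max_{i\le k}100^ie^{-vr}M_r(i)\Big\}.$$
Thus $N_r(0)=\omega$ and $N_r(k+1)\le CN_r(k)$.

\emph{Step 1: the recurrence.} For $i\le k$ and $a\in\mathcal B$, write $\approx$ for equality up to an error
$$C\epsilon\,100^{-i}e^{vr}N_r(k)\|a\|.$$
By Lemma \ref{rel}, $Z_r(\beta^iPa)\approx0$ if $P(\lambda)$ vanishes in $\Sk_1(N)$. By the same lemma, we can replace a curve in a word by its polynomial. This shows that a word containing a curve other than the $\lambda_e$ contributes at most $(\frac14+C\epsilon)N_r(k)$. So $N_r(k)$ can be computed from the monomials $\beta^i\lambda^p$ alone.

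Consider a pair $(h,z)$ from Proposition \ref{level}, and let $a$ be a monomial of degree at most $\epsilon r_0$. On a polyannulus around the torus $|\lambda_e|=\rho$, we have
$$\lambda_e(x')/\lambda_e(x)=1+O\Big(\frac{1+|x|}r\Big),\qquad\beta(\lambda(x'))=\beta(\lambda(x))+O\Big(\frac{1+|x|}r\Big).$$
Expand $\beta(\lambda(x'))^i$ by the binomial theorem, and use the Gaussian decay of $k_r$ and Cauchy's estimates. We get $z_r[\beta^ia]=\sum_s\beta^{i-s}a_s$, where
$$\|a_0-za\|+\sum_{s\ge1}100^s\|a_s\|\le C\epsilon\|a\|$$
for each coefficient of the $\gamma_B$. Replace the $\gamma_B$ in $z$ by their polynomials, so that $z\in\mathcal B$. Put $\vartheta_r=\kappa_{r'}/\kappa_r$. Monomials of higher degree are negligible, and $h_r\to h$ in $\mathcal B$. So \eqref{rec} gives, for all $a\in\mathcal B$,
\begin{equation}\label{approx}
Z_{r'}(\beta^iha)\approx\vartheta_rZ_r(\beta^iza),
\end{equation}
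at first with $N_r+N_{r'}$ in the error.

The functions $h$ have no common zero on the closed polydisc. So there are finitely many pairs and elements $g_\nu\in\mathcal B$ with $\sum g_\nu h_\nu=1$. Put $\mathbf z=\sum g_\nu z_\nu$. Then $Z_{r'}(\beta^ia)\approx\vartheta_rZ_r(\beta^i\mathbf za)$. This implies $N_{r'}(k)\le CN_r(k)$, which removes $N_{r'}$ from the errors. Comparing with \eqref{approx}, we also get $Z_r(\beta^i(\mathbf zh-z)a)\approx0$ for every pair.

\emph{Step 2: the other characters are smaller.} Let $\mathcal J\subset\mathcal B$ be the closed ideal generated by the relations of $\Sk_1(N)$ and all the elements $\mathbf zh-z$. The maximal ideals of $\mathcal B/\mathcal J$ are characters $\sigma$ of $N$. By Proposition \ref{eig}, $|\mathbf z(\sigma)|\le e^{D\Vol(\sigma)/2\pi}$ at each of them. Hence the spectral radius of $\beta\mathbf z$ in $\mathcal B/\mathcal J$ is less than $e^{2Dv}$.

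Since $\beta$ is idempotent in the quotient, there is $L$ such that $\beta\mathbf z^L$ is the sum of an element of norm at most $e^{2DLv}/200$ and finitely many multiples of the generators of $\mathcal J$. We choose $\epsilon$ after $L$. Apply Step 1 $L$ times. For $1\le i\le k+1$, this gives
$$100^i\,|Z_{r+2DL}(\beta^ia)|\le\big(\tfrac12+C\epsilon\big)\,e^{v(r+2DL)}N_r(k)\|a\|.$$
Therefore $N_{r+2DL}(k+1)\le N_r(k)$. Take $\epsilon'\le1/4DL$ and $k=\lfloor\epsilon'r_0\rfloor$, and iterate from the level $r_0-2DLk$. We obtain
\begin{equation}\label{gap}
M_{r_0}(k)\le100^{-k}\omega e^{vr_0}.
\end{equation}

\emph{Step 3: even words.} Now let $r=r_0$. Let $E(i)$ be defined like $M_r(i)$, using only even words. Put $\tau=10^{-k}\omega e^{vr}$ and $\mu=\max_{i\le k}10^iE(i)$. By \eqref{gap}, $10^kE(k)\le\tau$. For $1\le i<k$, Lemma \ref{rel} applied to $\beta-\beta^2$ gives
$$10^iE(i)\le\big(\tfrac1{10}+C\epsilon\big)\mu+\tau.$$
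Hence $\mu\le E(0)+2\tau$, and $E(1)\le(E(0)+2\tau)/10$.

A nonempty even word $w$ contains a nonempty set of at most $|H_1(N;\Z/2)|$ letters whose product $u$ is even. Move them to the end, so that $w$ becomes $w'u$. This costs $C\epsilon E(0)+\tau$, relative to $W(w)$. The element $u$ has the same value $u_0$ at all geometric characters, and $|u_0|\le W(u)/4$. Moreover $(u-u_0)(1-\beta)=0$ in $\Sk_1(N)$. So Lemma \ref{rel} gives
$$\frac{|Z_r(w)|}{W(w)}\le E(1)+\tfrac14\big(E(0)+E(1)\big)+C\epsilon E(0)+2\tau\le\tfrac12E(0)+C\tau.$$
It follows that $E(0)\le|Z_r(N)|+C\tau$. Since $\tau\le e^{(v-2c)r}$ for some $c>0$ and all large $r$, the theorem holds with $\rho$ replaced by the largest weight.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Let $N=DM$, so that $v=\Vol(M)/2\pi$. Proposition \ref{upper} with the empty word gives $|Z_r(N)|\le e^{vr+o(r)}$.

For the opposite inequality, choose $\Sigma$ containing the knots of Proposition \ref{lower}, and let $\rho,\epsilon,c$ be given by Theorem \ref{remove}. Increase $\rho$ and decrease $c$ if necessary. Then the inequality of that theorem also holds for the monomial insertions with $|w|>\epsilon r$, by Proposition \ref{upper} and the comment after \eqref{sum}. For $0<\delta<c$ and all large $r$, Proposition \ref{lower} now gives
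$$1\le e^{-(v-\delta)r}\big(|Z_r(N)|+e^{(v-c)r}\big).$$
Hence $|Z_r(N)|\ge\frac12e^{(v-\delta)r}$ for all large odd $r$. Letting $\delta\to0$ and using the doubling formula, we conclude that
$$\lim_{r\to\infty}\frac{2\pi}r\log|\mathrm{TV}_r(M)|=2\pi v=\Vol(M).\qedhere$$
\end{proof}

\end{document}
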